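\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{LabeledProof}[1]{\par\medskip\noindent{\bf Proof of #1: }}{\qed\par\medskip}
\newcommand{\BfPara}[1]{\smallskip\noindent{\bf #1.}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Opt}{\mbox{\sc Opt}}
\newcommand{\Build}{\mbox{\sc Build}}

\begin{document}

\title{On Portal Decompositions and Near-Optimal Random Tree Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of embedding a given finite metric into a random tree with as little distortion as that metric allows. The tree may never shorten a distance, and the distortion is the largest factor by which a distance grows in expectation. Distortion $O(\log n)$ is achievable on every $n$-point metric, but the optimum for a particular metric can be much smaller.

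We give a randomized polynomial time algorithm that achieves distortion $O(D\log 2D)$ on every metric whose optimal distortion is $D$. The bound depends on neither the number of points nor the aspect ratio. The algorithm rounds a flow relaxation into a hierarchy of decompositions whose cells are glued to each other at portals, and then straightens the resulting tree. To our knowledge, the best earlier approximation ratio for this problem was the $O(\log n)$ implied by the worst-case bound, even for constant $D$.
\end{abstract}

\section{Introduction}
This paper is about approximation algorithms for probabilistic tree embedding. The input is a metric $(X,d)$ on $n$ points. The task is to sample an edge-weighted tree $T$ containing $X$ such that, for all $x,y\in X$, we always have $d_T(x,y)\ge d(x,y)$, and $\E\, d_T(x,y)\le D\cdot d(x,y)$. The quality of a solution is its {\em distortion} $D$. We write $\Opt$ for the infimum of the distortions achievable for the input.

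The worst case is well understood: $\Opt=O(\log n)$ for every metric, and this is tight~\cite{bartal,frt}. Our interest is in competing with $\Opt$ on each input. If the tree is required to be an ultrametric, then the best distortion can be approximated within a constant factor~\cite{mst}. That result does not carry over to general trees. For instance, $n$ equally spaced points on a line have $\Opt=1$, yet random ultrametrics need distortion $\Omega(\log n)$ on them~\cite{bartal}. An ultrametric pays for cutting the space at every distance scale, whereas a general tree can keep a long path intact. An algorithm that competes with $\Opt$ must discover where to do so.

\BfPara{Motivation} Many algorithms for network design, labeling and online problems sample a tree and solve the problem on it. Their guarantees are proportional to the distortion. An embedding that is near-optimal for the input lets all of these algorithms benefit from a favorable metric, with no need to know what makes it favorable. There is also a recognition question behind the problem: can one efficiently distinguish metrics of bounded distortion from metrics of large distortion?

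\subsection{Our results and techniques}
Our main result is an approximation ratio that is logarithmic in the optimum.
\begin{itemize}
\item {\bf Near-optimal embeddings:} For every metric, we can sample in expected polynomial time from a tree embedding of distortion $O(\Opt\cdot\log(2\,\Opt))$. (Corollary~\ref{cor:main})
\item {\bf Individual targets:} Suppose each pair is given a target $\beta(x,y)\le D\cdot d(x,y)$, and some tree embedding meets all the targets in expectation. Then we can meet all of them within a factor $O(\log 2D)$. (Theorem~\ref{thm:main})
\end{itemize}
Thus the algorithm attains constant distortion whenever constant distortion is possible. Its approximation ratio is never worse than $O(\log\log n)$.

A recursive construction that glues small trees together has a familiar weakness: the detours taken at different scales multiply. We avoid it by charging a pair for the {\em diameter} of its tree path in $(X,d)$, and not for the length of the path. Our first step shows that this change costs only a constant factor.
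\begin{itemize}
\item {\bf From diameters to lengths:} Every tree on $X$ can be turned into a random tree in which the expected distance of a pair is at most a constant times the diameter of its original path. (Section~\ref{sec:straight})
\end{itemize}
The same step, applied to an optimal embedding, shows that paths to the root may be assumed not to linger in any ball. This gives a linear program of polynomial size, in which each point sends a short flow out of a ball at each scale (Section~\ref{sec:lp}). We round the program one scale at a time.
\begin{itemize}
\item {\bf From flows to portal decompositions:} The flows at scale $r$ yield a random partition into cells of radius $r/2$, together with a forest on the cells whose edges pass through portals. If the flows of two points differ only near those points, then the two almost always share a cell or are joined through a nearby portal. (Section~\ref{sec:portal})
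\item {\bf From portal decompositions to trees:} Recursing on the cells gives a tree whose paths have small expected diameter. (Section~\ref{sec:tree})
\end{itemize}
Here ``near'' means within $r/M$, where $M=\Theta(D^2)$. The $\log M$ scales between $r/M$ and $r$ account for the only nonconstant loss.

\subsection{Related work}
Random tree embeddings go back to Alon, Karp, Peleg and West~\cite{akpw}, who considered spanning trees, and to Bartal~\cite{bartal}. Fakcharoenphol, Rao and Talwar~\cite{frt} proved the optimal worst-case bound. Krauthgamer and Roughgarden~\cite{kr} advocated guarantees relative to the input for metric decompositions, and obtained them by rounding labeling programs in the manner of Kleinberg and Tardos~\cite{kt}. Munagala, Sankar and Taylor~\cite{mst} used metric labeling for their constant-factor approximation for ultrametrics, which is the earlier result closest to ours. Chawla, Filtser, Sheridan and Trachtenberg~\cite{cfst} study the ultrametric problem with outliers. Our cells are also formed by the Kleinberg--Tardos rule. The new feature is that their boundaries are assembled from sampled cuts, each of which can be repaired at one portal.

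For embedding into a single tree, B\u{a}doiu, Indyk and Sidiropoulos~\cite{bis} achieve distortion $(c\log n)^{O(\sqrt{\log\Delta})}$, where $c$ is the optimum and $\Delta$ is the aspect ratio. That optimum is a different benchmark. On an $n$-cycle it is $\Omega(n)$, while $\Opt\le 2$.

The diameter distance is used by Bonk and Meyer~\cite{bm} for quasiconformal trees, and in discrete form by Chen, Tan and Xu~\cite{ctx} for tree covers. Two analytic relatives of our straightening lemma are the work of Freeman and Gartland~\cite{fg} on Lipschitz-free spaces of quasiconformal trees, and Gartland's embedding of snowflaked intervals into random ultrametrics~\cite{gartland}. The idea of shortcutting a path once it becomes too long is familiar from shallow-light trees~\cite{kry}. We add a random delay to each shortcut.

\section{Definitions and notations}
Let $n\ge2$, and scale $d$ so that the smallest positive distance is $2$. We write $B(o,r)$ for the closed ball of radius $r$ around $o$. The {\em levels} are $i=0,\dots,L$, with radii $r_i=2^i$, where $L$ is the least integer for which $r_L$ is at least the diameter of $X$. Note that $L$ is polynomial in the input length. Logarithms are to base $2$. Our algorithms may draw uniform and exponential random variables at unit cost.

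\BfPara{Trees} A {\em tree embedding} is a random edge-weighted tree that contains $X$, possibly has other vertices, and always satisfies $d_T\ge d$ on $X$.

\begin{definition}[Located tree]
A located tree is a tree in which every vertex has a location in $X$ and the length of every edge is the distance between the locations of its ends. Its {\em diameter distance} $q_T(v,w)$ is the diameter in $(X,d)$ of the set of locations on the path from $v$ to $w$.
\end{definition}

For vertices $v$ and $w$, we let $d(v,w)$ denote the distance between their locations. Then $d\le q_T\le d_T$. A located tree {\em on} $C\subseteq X$ has, for each $x\in C$, a designated vertex located at $x$, which we also call $x$. A random located tree on $X$ is therefore a tree embedding.

\BfPara{Known tools} We use two published results.

Gupta's theorem~\cite{gupta} states that, given a weighted tree $T$ containing $X$, one can compute in polynomial time a weighted tree $T_1$ with vertex set $X$ such that $d_T\le d_{T_1}\le 8d_T$ on $X$.

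The Mecke formula~\cite[Chapter 4]{lp} states that, for a Poisson process $\Pi$ with $\sigma$-finite atomless intensity $\nu$ and a measurable $g\ge0$,
\[
\E\sum_{\text{distinct }p_1,\dots,p_a\in\Pi} g(p_1,\dots,p_a,\Pi)
=\int \E\, g\big(p_1,\dots,p_a,\Pi\cup\{p_1,\dots,p_a\}\big)\,d\nu^a .
\]

\section{Diameter distance and path length}
\label{sec:straight}
In this section we show how to straighten a located tree. The proof is in Section~\ref{proofs:straight}.

\begin{lemma}
\label{lem:straight}
Given a rooted located tree $T$, we can sample in polynomial time a rooted located tree $T'$, in which each vertex of $T$ is represented by a vertex with the same location, such that the following hold.
\begin{enumerate}
\item[(a)] $\E\, d_{T'}(v,w)\le 1600\, q_T(v,w)$ for all vertices $v,w$ of $T$.
\item[(b)] The locations on the root path of $v$ in $T'$ form a subsequence of those on its root path in $T$. Every subpath of this path in $T'$ has length at most $16$ times the diameter of its set of locations.
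\end{enumerate}
\end{lemma}

\BfPara{Algorithm} Contract the edges of length zero. Let $p(v)$ be the parent of $v$. For an ancestor $s$ of $t$, let $(s,t]$ be the path from $s$ to $t$ without $s$. Of two vertices on a root path, the one closer to the root is {\em older}.

We first give each vertex $v$ a {\em stack} $S(v)$. This is a subsequence of its root path that starts at the root and ends at $v$. Its {\em height} $h(v)$ is the sum of the distances between consecutive terms. The stack of the root is the root alone. For any other $v$, put
\[
h^+(v)=h(p(v))+d(p(v),v),
\]
and let $a(v)$ be the oldest $a\in S(p(v))$ with
\begin{equation}
\label{eq:trigger}
h^+(v)-h(a)\ge 2d(a,v).
\end{equation}
If there is none, let $a(v)=p(v)$. Define $S(v)$ to be $S(a(v))$ followed by $v$, and put $c_v=d(a(v),v)$.

Call $v$ {\em delayed} if $a(v)\ne p(v)$ and $d(p(v),v)\le c_v$. The {\em long route} of a delayed vertex $v$ follows $S(p(v))$ from $a(v)$ to $p(v)$ and then steps to $v$. For each delayed $v$, draw $\theta_v$ uniformly from
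\[
I_v=\big(h(v),\,h(v)+c_v/3\big].
\]
For $x$ in the subtree of $v$, let $H(v,x)=\max_{w\in(v,x]}h^+(w)$, with $H(v,v)=-\infty$. We say that $v$ is {\em pending at} $x$ if $v$ is delayed and $H(v,x)<\theta_v$.

Obtain the sequence $R(x)$ from $S(x)$ by replacing the step from $a(v)$ to $v$ with the long route of $v$, for every $v\in S(x)$ that is pending at $x$. The output $T'$ is the trie of these sequences. Its vertices are their nonempty prefixes, each located at its last term, and $x$ is represented by $R(x)$.

\section{A flow relaxation}
\label{sec:lp}
We now describe the linear program. Fix $D\ge1$ and targets $\beta(x,y)\le D\cdot d(x,y)$. The program also involves an absolute constant $K\ge1$ and a parameter $M\ge 8$.

Add a sink $\infty$ to $X$. An {\em arc} is a pair $\alpha=(z,z')$ with $z\in X$, $z'\in X\cup\{\infty\}$ and $z'\neq z$. We write $z_\alpha=z$ for its tail. At a level of radius $r$, put
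\[
\ell_\alpha=\min\{1,\,d(z,z')/r\},\qquad
s_\alpha(x,y)=d(x,z)+d(y,z)+r\ell_\alpha ,
\]
where $\ell_\alpha=1$ if $z'=\infty$. The arc is {\em near} the pair $x,y$ if $s_\alpha(x,y)\le r/M$, and {\em far} otherwise.

For each level $i\ge1$, each center $o\in X$ and each $x\in X$, the program has a unit flow $f_x$ from $x$ to $\infty$, with values $f_x(\alpha)\in[0,1]$. We leave $i$ and $o$ out of the notation, and write
\[
m_\alpha(x,y)=\ell_\alpha\,|f_x(\alpha)-f_y(\alpha)|,\qquad m(x,y)=\sum_\alpha m_\alpha(x,y).
\]
There are also variables $b_i(x,y)\ge0$, which do not depend on $o$. For all $i$ and $o$ we require
\begin{align}
\textstyle\sum_\alpha \ell_\alpha f_x(\alpha)&\le K && (x\in X),\label{lp:mass}\\
m(x,y)&\le KD\,d(x,y)/r_i && (x,y\in B(o,2r_i)),\label{lp:lip}\\
\textstyle\sum_\alpha m_\alpha(x,y)\min\{r_i,\,M s_\alpha(x,y)\}&\le b_i(x,y) && (x,y\in B(o,2r_i)).\label{lp:cost}
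\end{align}
The levels are tied together by
\begin{equation}
\label{lp:sum}
\sum_i b_i(x,y)\le K\log M\cdot\beta(x,y)\qquad(x,y\in X).
\end{equation}
With auxiliary variables for the absolute values, this is a linear program of polynomial size. The next lemma, proved in Section~\ref{proofs:lp}, fixes the value of $K$.

\begin{lemma}
\label{lem:feasible}
There is an absolute constant $K$ such that, for every $M\ge8$, the program is feasible whenever some tree embedding satisfies $\E\, d_T(x,y)\le\beta(x,y)$ for all $x,y$.
\end{lemma}

\section{Portal decompositions}
\label{sec:portal}
In this section we round the flows of one level. Fix a feasible solution, a level $i\ge1$ and a center $o$, and let $r=r_i$. The proofs are in Section~\ref{proofs:portal}.

\begin{definition}[Portal decomposition]
A portal decomposition is a forest, whose nodes are called {\em cells}, with the following data.
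\begin{enumerate}
\item {\bf Centers:} Every cell $P$ has a center $o_P\in X$.
\item {\bf Homes:} Every $x\in X$ has a home cell, whose center is within $r/2$ of $x$.
\item {\bf Portals:} Every edge carries an arc $\alpha$. Its tail $z_\alpha$, the {\em portal} of the edge, is within $r/2$ of the centers of both end cells.
\end{enumerate}
A pair $x,y$ is {\em kept} if the two points have the same home. It is {\em bridged by $\alpha$} if their homes are joined by an edge that carries $\alpha$, and $\alpha$ is near the pair. Otherwise it is {\em lost}.
\end{definition}

\begin{lemma}
\label{lem:portal}
There is an absolute constant $c\ge1$ with the following property. If $M\ge 2KD$, then we can sample in expected polynomial time a portal decomposition such that, for all $x,y\in B(o,r)$ and all arcs $\alpha$,
\[
\Pr[x,y\text{ is lost}]\le c\,b_i(x,y)/r,\qquad
\Pr[x,y\text{ is bridged by }\alpha]\le c\,m_\alpha(x,y).
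\]
\end{lemma}

\subsection{The algorithm}

\BfPara{Candidates} Candidates arrive over the time interval $[0,\infty)$ as a Poisson process. A candidate $j$ consists of an arc $\alpha$, an offset $u\in[0,\ell_\alpha]$ and a threshold $\tau\in[0,1]$. For each arc, the intensity is Lebesgue measure in $u$, $\tau$ and time. The {\em bit} of a point $x$ at this candidate is $1$ if $\tau<f_x(\alpha)$, and $0$ otherwise.

Let $\psi$ be the continuous function that is $0$ outside $(1/8,1/2)$, is $1$ on $[1/4,3/8]$, and is linear on the two remaining intervals. It is $8$-Lipschitz. Define
\[
\phi_j(x)=\psi\big(d(x,z_\alpha)/r+u\big),\qquad \phi_j(\infty)=0 .
\]
Let $J(x)$ be the arrival time of the first candidate $j$ at which $x$ has bit $1$ and $\phi_j(x)=1$. A candidate $j$ is {\em relevant} to $x$ if it arrives no later than $J(x)$, the bit of $x$ at $j$ is $1$, and $\phi_j(x)>0$. We only need the candidates up to time $\max_xJ(x)$.

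\BfPara{Tests} Each candidate $j$ has its own independent test, which estimates $\phi_j$ from the flows. The test has rounds $k=1,\dots,k^*$, where $k^*$ is the least integer with $2n\exp(-2^{k^*}/(2^{18}K))\le1/2$. Put
\[
t_k=8^k,\qquad \epsilon_k=2^{-k}/16,\qquad g_k=1/4-4\epsilon_k .
\]
Round $k$ is an independent Poisson process of {\em cuts} $(\alpha,\tau)$, $\tau\in[0,1]$, with intensity $t_k\ell_\alpha\,d\tau$ on each arc $\alpha$. As before, the bit of $x$ at the cut is $1$ exactly when $\tau<f_x(\alpha)$. For a cut $\gamma$, let $z_\gamma$ be the tail of its arc.

A {\em token} is either a point $x$ with its bits, located at $x$, or the {\em twin} of a cut $\gamma$. The twin is located at $z_\gamma$. It has the same bits as $z_\gamma$ at all candidates and cuts, except that its bit at $\gamma$ is flipped.

For $\alpha=(z,z')$, let $\sigma_\alpha=(\phi_j(z)-\phi_j(z'))/\ell_\alpha$, and note that $|\sigma_\alpha|\le8$. For a token $\xi$, define the estimate
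\[
Z_k(\xi)=\frac1{t_k}\sum\sigma_\alpha,
\]
where the sum is over the cuts $(\alpha,\tau)$ of round $k$ at which $\xi$ has bit $1$. Round $k$ is {\em accurate at} a point $x$ if $|Z_k(x)-\phi_j(x)|\le\epsilon_k-8/t_k$. We resample the test until round $k^*$ is accurate at every point. Let $\kappa_j(x)$ be the least $k$ such that rounds $k,\dots,k^*$ are all accurate at $x$.

Round $k$ is {\em decisive} for $\xi$ if $|Z_k(\xi)-1/2|>g_k$. The test {\em accepts} $\xi$ if there is a decisive round and the last such round has $Z_k(\xi)>1/2$.

\BfPara{Cells} The {\em label} of a token is the first candidate at which it has bit $1$ and whose test accepts it. A cut $\gamma$ in round $k$ of the test of $j$ is {\em active} if $j$ is relevant to $z_\gamma$ and $k\le\kappa_j(z_\gamma)$. The {\em signature} of a token consists of its label and its bits at all active cuts.

The cells are the signatures of the points and of the twins of active cuts. The center of a cell is the tail of the arc of its label. The home of a point is its signature. Every active cut $\gamma$ contributes one edge, which carries the arc of $\gamma$ and joins the signature of $z_\gamma$ to that of the twin of $\gamma$.

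\BfPara{Remark} It would be simpler to compare $\phi_j(x)$ with a random threshold. But a boundary made in this way comes with no portal, and we would pay for it at every level, as an ultrametric does. The tests replace it with a boundary made of cuts. The last round guarantees that the cells are small. The earlier rounds ensure that only a constant expected number of cuts with bit $1$ matter to any one point.

\section{From portal decompositions to trees}
\label{sec:tree}
Set $M=AD^2$ and $\lambda=KD\log M$, where $A\ge8$ is an absolute constant. Since $M/\lambda\ge A/(K(\log A+2))$, we can choose $A$ so that
\begin{equation}
\label{eq:M}
M\ge 8c\lambda\ge 8cKD .
\end{equation}

The procedure $\Build(i,o,C,Q)$ takes a nonempty set $C\subseteq B(o,r_i)$ and a list $Q$ of pairs from $C$, called {\em demands}. It returns a located tree on $C$.
\begin{enumerate}
\item If $i=0$, then $C=\{o\}$. Return a single vertex.
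\item Using fresh randomness, sample a portal decomposition for $i$ and $o$. For each cell $P$, let $C_P$ be the set of points of $C$ whose home is $P$, and let $Q_P$ be the list of demands that are kept in $P$.
\item For each bridged demand $x,y$, let $P$ and $P'$ be the homes of $x$ and $y$, and let $z$ be the portal of the edge $PP'$. Mark this edge. Add $z$ to $C_P$ and to $C_{P'}$. Add the demand $x,z$ to $Q_P$ and the demand $z,y$ to $Q_{P'}$.
\item For each $P$ with $C_P\ne\emptyset$, compute $T_P=\Build(i-1,o_P,C_P,Q_P)$. These trees have disjoint vertex sets.
\item For each marked edge $PP'$ with portal $z$, join the vertex $z$ of $T_P$ to the vertex $z$ of $T_{P'}$. The result is a forest. Complete it to a tree with arbitrary edges, and return that tree.
\end{enumerate}
The first call has $i=L$, an arbitrary center, $C=X$, and all pairs as demands. The following statements are proved in Section~\ref{proofs:tree}.

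\begin{lemma}
\label{lem:build}
The first call runs in expected polynomial time. It returns a located tree $T$ on $X$ with $\E\,q_T(x,y)\le 8c\sum_i b_i(x,y)$ for all $x,y\in X$.
\end{lemma}

\begin{theorem}
\label{thm:main}
Given $(X,d)$, a number $D\ge1$ and targets $\beta(x,y)\le D\cdot d(x,y)$, a deterministic polynomial time algorithm does one of the following.
\begin{enumerate}
\item It correctly reports that no tree embedding has $\E\,d_T(x,y)\le\beta(x,y)$ for all $x,y$.
\item It returns an expected polynomial time sampler for a tree embedding with vertex set $X$ that has $\E\,d_T(x,y)\le O(\log 2D)\cdot\beta(x,y)$ for all $x,y$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:main}
For every finite metric, we can sample in expected polynomial time from a tree embedding of distortion $O(\Opt\cdot\log(2\,\Opt))$. The value $\Opt$ can be approximated within a factor $O(\log(2\,\Opt))$ in deterministic polynomial time.
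\end{corollary}

\section{Proofs for Section~\ref{sec:straight}}
\label{proofs:straight}
Two facts follow directly from the definition of the stacks. If $b\in S(x)$, then $S(b)$ is a prefix of $S(x)$. Also, such a $b$ belongs to the stack of every vertex between $b$ and $x$. In addition, $h(v)\le h^+(v)$ by the triangle inequality.

\begin{lemma}
\label{lem:stack}
The stacks have the following properties.
\begin{enumerate}
\item[(i)] If $b\in S(v)$, then $d(b,v)\le h(v)-h(b)\le2d(b,v)$.
\item[(ii)] If $s$ is an ancestor of $t$, then $H(s,t)\le h(s)+4q_T(s,t)$.
\item[(iii)] If $v$ is delayed, then $h^+(v)\ge h(v)+c_v$, and its long route has length at most $5c_v$.
\item[(iv)] If $v$ is a delayed ancestor of $x$ and $v\notin S(x)$, then $H(v,x)\ge h(v)+c_v/3$. In particular, every vertex that is pending at $x$ lies in $S(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The lower bound is the triangle inequality. The upper bound is clear when $b$ is $v$ or $a(v)$. An older $b$ violates~\eqref{eq:trigger}, and $h(v)\le h^+(v)$.

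(ii) Let $\delta=q_T(s,t)$ and $x\in(s,t]$. Let $v$ be the oldest vertex of $S(x)$ in $(s,x]$. Then $a(v)\in S(s)$, so
\[
h(v)\le h(a(v))+d(a(v),s)+\delta\le h(s)+\delta .
\]
By (i), $h(x)\le h(s)+3\delta$. This also holds for $x=s$. Finally, $h^+(w)\le h(p(w))+\delta$ for every $w\in(s,t]$.

(iii) The long route has length $h^+(v)-h(a(v))$. By~\eqref{eq:trigger} this is at least $2c_v$, which gives the first claim. By (i) it is at most $2d(a(v),p(v))+d(p(v),v)\le5c_v$.

(iv) Let $w$ be the oldest vertex of $(v,x]$ with $v\notin S(w)$, and let $b=a(w)$. Then $v\in S(p(w))$, and $b$ is a vertex of $S(v)$ older than $v$. We have
\[
h(v)-h(b)\le 2d(b,v)-c_v .
\]
Indeed, this is an equality if $b=a(v)$. If $b$ is older, then it violates~\eqref{eq:trigger} at $v$, and we apply (iii).

Let $y=h^+(w)-h(v)$. Since $v\in S(p(w))$, we have $y\ge d(v,w)$. Since $b\neq p(w)$, it satisfies~\eqref{eq:trigger} at $w$. Hence
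\[
y+h(v)-h(b)\ge2d(b,w)\ge2d(b,v)-2y .
\]
The two displays give $3y\ge c_v$.
\end{proof}

\begin{LabeledProof}{Lemma~\ref{lem:straight}}
Items (i)--(iv) refer to Lemma~\ref{lem:stack}. The running time and the subsequence property are clear.

For the rest of (b), consider a subpath of $R(x)$ whose locations have diameter $\delta$. It consists of at most two portions of long routes and at most one stretch between two vertices of $S(x)$. By (i), each portion has length at most $3\delta$. By (i) and (iii), the stretch has length at most $10\delta$. The total is at most $16\delta$.

For (a), we split the path at the lowest common ancestor. It then suffices to prove $\E\,d_{T'}(s,t)\le800\delta$ when $s$ is a proper ancestor of $t$ and $\delta=q_T(s,t)$. Let $V_1$ be the set of $v\in S(s)$ that are pending at $s$ but not at $t$. Let $V_2$ be the set of $v\in(s,t]$ that are not pending at $t$ and for which $a(v)$ is older than $s$. For $v\in V_1\cup V_2$ we have $a(v)\in S(s)$. Let $b$ be the oldest among $s$ and these vertices $a(v)$, and put $W=h(s)-h(b)$.

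We first claim that
\begin{equation}
\label{eq:prefix}
d_{T'}(s,t)\le10W+20\delta .
\end{equation}
No vertex of $S(b)$ lies in $V_1$, by the choice of $b$. So a vertex of $S(b)$ is pending at $s$ if and only if it is pending at $t$. The part of $R(s)$ after $b$ has length at most $5W$. We show that $R(t)$ agrees with $R(s)$ up to $b$, and bound the rest of $R(t)$. Let $v^*$ be the oldest vertex of $S(t)$ in $(s,t]$, and let $b_0=a(v^*)\in S(s)$.

Suppose that $b=b_0$ or that $b$ is older than $b_0$. Then $b\in S(t)$, so the two sequences agree up to $b$. The rest of $R(t)$ has length at most $5(h(t)-h(b))\le5W+20\delta$, by (ii).

Suppose instead that $b_0$ is older than $b$. Then $v^*\notin V_2$, so $v^*$ is pending at $t$, and $R(t)$ uses its long route. We check that $b\in S(p(v^*))$. This is clear if $p(v^*)=s$. Otherwise, let $v'$ be the oldest vertex of $S(p(v^*))$ in $(s,t]$. It is not in $S(t)$, so it is not pending at $t$. Thus $a(v')=s$ or $v'\in V_2$, and in both cases $b\in S(a(v'))$, as required.

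It follows that $R(t)$ runs from $b_0$ to $b$ along $S(b)$. The vertices of $S(b)$ after $b_0$ are not in $S(t)$, so they are pending at neither $t$ nor $s$. Hence $R(s)$ does the same, and the two sequences agree up to $b$. By (i)--(iii), the rest of $R(t)$ has length at most
\[
h^+(v^*)-h(b)+5\big(h(t)-h(v^*)\big)\le W+14\delta .
\]
This proves~\eqref{eq:prefix}.

It remains to show that $\E\,W\le78\delta$. Note that $W$ is the largest value of $h(s)-h(a(v))$ over $v\in V_1\cup V_2$, or $0$ if there is no such $v$.

{\em The set $V_1$.} By (ii), a delayed $v\in S(s)$ can lie in $V_1$ only if $\theta_v$ belongs to
\[
I'_v=I_v\cap\big(H(v,s),\,h(s)+4\delta\big].
\]
Each $I'_v$ is contained in $(h(s),h(s)+4\delta]$. These intervals are disjoint: if $v$ is older than $v'$, then (iii) gives $\sup I_{v'}\le h^+(v')\le H(v,s)$. The event $\theta_v\in I'_v$ has probability $3|I'_v|/c_v$, and it implies $h(s)-h(a(v))\le\theta_v-h(a(v))\le4c_v/3$. So $V_1$ contributes at most $4\sum_v|I'_v|\le16\delta$ to $\E\,W$.

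{\em The set $V_2$.} For $v\in V_2$, (i) gives $h(s)-h(a(v))\le2c_v+2\delta$. The vertices with $c_v\le12\delta$ therefore contribute at most $26\delta$ to the maximum. Let $v$ be the oldest vertex of $(s,t]$ with $c_v>12\delta$, if there is one. It is delayed, because $d(p(v),v)\le\delta$. By (ii), $H(v,t)\le h(v)+4\delta<h(v)+c_v/3$. By (iv), $v$ stays on the stack all the way to $t$, so every $w\in(v,t]$ has $c_w\le\delta$. Thus $v$ is the only vertex of its kind. It fails to be pending at $t$ with probability at most $12\delta/c_v$, and then contributes at most $3c_v$. This adds at most $36\delta$ to $\E\,W$, for a total of $78\delta$.
\end{LabeledProof}

\section{Proofs for Section~\ref{sec:lp}}
\label{proofs:lp}
\begin{LabeledProof}{Lemma~\ref{lem:feasible}}
Sample $T$ from the given embedding, and apply Gupta's theorem to get a tree $T_1$ with vertex set $X$. Since its distances dominate $d$, we have $q_{T_1}\le8d_T$. Regard $T_1$ as a located tree, root it, and apply Lemma~\ref{lem:straight}. The resulting tree $T'$ satisfies $\E\,d_{T'}(x,y)=O(\beta(x,y))$, and the root path of each $x$ has distinct locations.

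Fix $T'$, a level of radius $r$ and a center $o$. For $x\in B(o,3r)$, follow the path from $x$ towards the root for as long as it stays in $B(o,3r)$, and then step to $\infty$. For any other $x$, step directly to $\infty$. Let $f_x$ be the unit flow along this path. By Lemma~\ref{lem:straight}(b),
\[
\sum_\alpha\ell_\alpha f_x(\alpha)\le16\cdot6+1=97 .
\]

Let $x,y\in B(o,2r)$ and $t=d_{T'}(x,y)$. If $t>r$, then $m(x,y)\le194$, and the left side of~\eqref{lp:cost} is at most $194r$.

If $t\le r$, then the path between $x$ and $y$ stays in $B(o,3r)$. So $f_x$ and $f_y$ differ only on arcs of this path. Hence $m(x,y)\le t/r$, and each of these arcs has $s_\alpha(x,y)\le2t$. The left side of~\eqref{lp:cost} is then at most $\min\{t,\,2Mt^2/r\}$.

In both cases $m(x,y)\le194\,t/r$. Our bound on~\eqref{lp:cost} does not depend on $o$, and we take it as $b_i(x,y)$. Then
\[
\sum_i b_i(x,y)\le\sum_{r_i<t}194\,r_i+\sum_{t\le r_i\le2Mt}t+\sum_{r_i>2Mt}\frac{2Mt^2}{r_i}=O(t\log M).
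\]
Now average the flows and the $b_i$ over $T'$. The left sides of the constraints are convex, so the averages are feasible when $K$ is a large enough absolute constant.
\end{LabeledProof}

\section{Proofs for Section~\ref{sec:portal}}
\label{proofs:portal}
The hidden constants in this section depend only on $K$. Since $f_x$ is a unit flow, every function $F$ on $X\cup\{\infty\}$ satisfies
\begin{equation}
\label{eq:flow}
\sum_{\alpha=(z,z')}f_x(\alpha)\big(F(z)-F(z')\big)=F(x)-F(\infty).
\end{equation}
For $Y\subseteq X$, let $N(Y)$ be the number of candidates that are relevant to some point of $Y$, and let $J(Y)=\max_{x\in Y}J(x)$.

\begin{lemma}
\label{lem:candidates}
Each $J(x)$ is exponential with rate at least $1/8$. If $1\le|Y|\le4$, then $\E\,J(Y)^2=O(1)$ and $\E\,N(Y)^2=O(1)$.
\end{lemma}

\begin{proof}
Let $F(w)$ be the point of $[1/4,3/8]$ closest to $d(x,w)/r$, and let $F(\infty)=3/8$. For an arc $\alpha=(z,z')$, the difference $F(z')-F(z)$ is at most the measure of the offsets $u\in[0,\ell_\alpha]$ with $d(x,z)/r+u\in[1/4,3/8]$. By~\eqref{eq:flow}, the candidates at which $x$ has bit $1$ and $\phi_j(x)=1$ arrive at rate at least $F(\infty)-F(x)=1/8$.

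By~\eqref{lp:mass}, all candidates at which $x$ has bit $1$ arrive at rate at most $K$. So $N(\{x\})$ is geometric with success probability at least $1/(8K)$. The moment bounds follow.
\end{proof}

The next lemma concerns a test before any resampling. There we set $\kappa_j(x)=k^*+1$ if the last round is inaccurate at $x$.

\begin{lemma}
\label{lem:tail}
Fix a candidate $j$, and sample its test once. With probability at least $1/2$, round $k^*$ is accurate at every point. Moreover, even after any two or fewer fixed cuts are added to the test, we have $\Pr[\kappa_j(x)\ge k]\le p_k$ for all $x$ and $k$, where $p_k=O(\exp(-\Omega(2^k)))$.
\end{lemma}

\begin{proof}
First consider the test with no added cuts. By~\eqref{eq:flow}, $\E\,Z_k(x)=\phi_j(x)$. The cuts at which $x$ has bit $1$ have total intensity at most $Kt_k$, and each contributes at most $8/t_k$ in absolute value. We use the moment generating function of a Poisson sum, with $e^y-1-y\le y^2$ for $|y|\le1$. It gives
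\[
\E\exp\big(\eta\,(Z_k(x)-\phi_j(x))\big)\le\exp(64K\eta^2/t_k)\qquad(|\eta|\le t_k/8).
\]
Taking $\eta=\pm\epsilon_kt_k/(256K)$, we obtain
\[
\Pr\big[\,|Z_k(x)-\phi_j(x)|>\epsilon_k/2\,\big]\le2\exp\big(-2^k/(2^{18}K)\big).
\]
Two added cuts change $Z_k(x)$ by at most $16/t_k$, and $24/t_k\le\epsilon_k/2$ for $k\ge5$. So for $k\ge5$ the last display bounds the probability that round $k$ is inaccurate at $x$, with or without added cuts.

The first claim now follows from the choice of $k^*$. For the second, if $\kappa_j(x)\ge k\ge2$, then some round numbered at least $k-1$ is inaccurate at $x$. We sum over these rounds, and absorb the cases $k\le5$ in the constant.
\end{proof}

\begin{lemma}
\label{lem:verdict}
Let $\xi$ be a token located at $x$. The test of $j$ accepts $\xi$ if $\phi_j(x)=1$, and rejects it if $\phi_j(x)=0$. For any $k\ge\kappa_j(x)$, the verdict on $\xi$ is unchanged if the rounds after $k$ are ignored.
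\end{lemma}

\begin{proof}
The token differs from $x$ in at most one bit. So $|Z_k(\xi)-\phi_j(x)|\le\epsilon_k$ in every round that is accurate at $x$. If $\phi_j(x)\in\{0,1\}$, then round $k^*$ is decisive and gives the stated verdict.

If rounds $k$ and $k+1$ are both accurate at $x$, then
\[
|Z_k(\xi)-Z_{k+1}(\xi)|\le2\epsilon_k=g_{k+1}-g_k .
\]
So whenever round $k+1$ is decisive, round $k$ is decisive with the same verdict. We may therefore drop the last round repeatedly, down to round $\kappa_j(x)$.
\end{proof}

By Lemma~\ref{lem:verdict}, every token has a label, and this label is relevant to the location of the token.

An {\em item} is a candidate or a cut. It {\em separates} two tokens if their bits at it differ. Let $Y\subseteq X$. A candidate is {\em $Y$-important} if it is relevant to some point of $Y$. A cut $\gamma$ in round $k$ of the test of $j$ is {\em $Y$-important} if $j$ is relevant to some point of $Y\cup\{z_\gamma\}$, and $k\le\max\{\kappa_j(w):w\in Y\cup\{z_\gamma\}\}$. Active cuts are $Y$-important for every $Y$. A cut $\gamma$ is $\{z_\gamma\}$-important exactly when it is active.

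\begin{lemma}
\label{lem:agree}
If two tokens are located in $Y$ and no $Y$-important item separates them, then they have the same signature.
\end{lemma}

\begin{proof}
They agree at all active cuts. Let $j$ be the earlier of their labels. It is $Y$-important, so both tokens have bit $1$ at $j$. Let $k=\max_{w\in Y}\kappa_j(w)$. All cuts in the first $k$ rounds of the test of $j$ are $Y$-important, so the tokens have the same estimates in these rounds. By Lemma~\ref{lem:verdict} they get the same verdict. Hence $j$ is the label of both.
\end{proof}

\begin{lemma}
\label{lem:count}
Fix points $x,y$ and an arc $\alpha$ with tail $z$, and let $Y=\{x,y,z\}$. Let $U$ be the set of $\{x,y\}$-important cuts on $\alpha$ that separate $x$ from $y$.
\begin{enumerate}
\item[(a)] The expected number of $\{x,y\}$-important candidates on $\alpha$ that separate $x$ from $y$ is $O(m_\alpha(x,y))$. There are none if $\alpha$ is near the pair.
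\item[(b)] $\E\,|U|=O(m_\alpha(x,y))$.
\item[(c)] Call $(\gamma,\gamma')$ a {\em collision} if $\gamma\in U$, and $\gamma'\ne\gamma$ is a $Y$-important item that separates $x$ from $y$ or from $z$. The expected number of collisions is $O\big(m_\alpha(x,y)\,(m(x,y)+m(x,z))\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m_\alpha=m_\alpha(x,y)$. For each arc $\alpha'$, let $\mu_{\alpha'}=m_{\alpha'}(x,y)+m_{\alpha'}(x,z)$, and let $\mu=\sum_{\alpha'}\mu_{\alpha'}$.

(a) The candidates on $\alpha$ that separate $x$ from $y$ arrive at rate $m_\alpha$. A candidate added to the process can be relevant to a point $w$ only if it arrives by the old value of $J(w)$. By the Mecke formula, the expectation is at most $m_\alpha\,\E\,J(\{x,y\})=O(m_\alpha)$. If a candidate on $\alpha$ is relevant to $w\in\{x,y\}$, then $d(w,z)+r\ell_\alpha>r/8$. As $M\ge8$, the arc is then far.

(b) Condition on the candidates. By Lemma~\ref{lem:tail}, the law of a resampled test has density at most $2$ with respect to the Poisson law. So we may compute with the Poisson law, losing a factor $2$ for each test involved.

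At most $N(Y)$ tests can contribute to $U$. In round $k$ of such a test, the cuts on $\alpha$ that separate $x$ from $y$ have intensity $t_km_\alpha$. By Lemma~\ref{lem:tail}, an added cut in this round is important with probability at most $3p_k$. The Mecke formula bounds the conditional expectation of $|U|$ by
\begin{equation}
\label{eq:first}
6\,N(Y)\,m_\alpha\sum_kt_kp_k=O\big(N(Y)\,m_\alpha\big).
\end{equation}
Now apply Lemma~\ref{lem:candidates}.

(c) First count the collisions in which $\gamma'$ is a cut on a fixed arc $\alpha'$. Let $Y'=Y\cup\{z_{\alpha'}\}$, and condition on the candidates. There are at most $N(Y')^2$ choices for the two tests, which may coincide. If the cuts are added to rounds $k$ and $k'$, then both are important with probability at most $4p_{\max(k,k')}$. The Mecke formula for pairs bounds the conditional expectation by
\[
16\,N(Y')^2\,m_\alpha\,\mu_{\alpha'}\sum_{k,k'}t_kt_{k'}\,p_{\max(k,k')}=O\big(N(Y')^2\,m_\alpha\,\mu_{\alpha'}\big).
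\]
Taking expectations and summing over $\alpha'$ gives $O(m_\alpha\mu)$.

Next count the collisions in which $\gamma'$ is a candidate. Let $N'$ be the number of $Y$-important candidates that separate $x$ from $y$ or from $z$. By~\eqref{eq:first}, the expected count is $O(m_\alpha\,\E[N(Y)N'])$. The separating candidates arrive at rate at most $\mu$. Adding a candidate increases no $J(w)$, and so raises $N(Y)$ by at most one. By the Mecke formula,
\[
\E[N(Y)N']\le\mu\,\E\big[(N(Y)+1)\,J(Y)\big].
\]
This is $O(\mu)$ by the Cauchy--Schwarz inequality and Lemma~\ref{lem:candidates}.
\end{proof}

\begin{LabeledProof}{Lemma~\ref{lem:portal}}
We first check that the output is a portal decomposition. A token with label $j$ is located where $\phi_j>0$, hence within $r/2$ of the center of its cell. This gives the conditions on homes and portals. The edge of an active cut $\gamma$ changes the bit at $\gamma$, and no other edge does. A cycle through this edge would change that bit exactly once, which is impossible. So the graph on the cells is a forest.

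There are $n^2$ arcs, and $\E\,J(X)=O(\log n)$ by Lemma~\ref{lem:candidates}. We also have $t_{k^*}=O(\log^3n)$, and each test is sampled at most twice in expectation. The expected running time is therefore polynomial.

If $x,y$ is bridged by $\alpha$, then an active cut on $\alpha$ separates $x$ from $y$. By Lemma~\ref{lem:count}(b), this has probability $O(m_\alpha(x,y))$.

Now suppose that $x,y$ is not kept. By Lemma~\ref{lem:agree}, some $\{x,y\}$-important item separates $x$ from $y$. By Lemma~\ref{lem:count}(a) and (b), the probability that there is such an item on a far arc is $O(\sum_{\alpha\text{ far}}m_\alpha(x,y))$. Otherwise, the item is a cut $\gamma$ on a near arc $\alpha$. Let $z=z_\alpha$ and $Y=\{x,y,z\}$.

Assume that there is no collision $(\gamma,\gamma')$. Then $x$, $y$ and $z$ agree at all $Y$-important items other than $\gamma$. So one of $x,y$ agrees with $z$ at all $Y$-important items, and the other agrees in the same way with the twin of $\gamma$. By Lemma~\ref{lem:agree}, the homes of $x$ and $y$ are the signatures of $z$ and of the twin. These signatures differ. Lemma~\ref{lem:agree}, applied with the set $\{z\}$, then shows that $\gamma$ is active. Hence the pair is bridged by $\alpha$.

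It remains to bound the probability of a collision. For a near arc $\alpha$ we have $z_\alpha\in B(o,2r)$, so~\eqref{lp:lip} gives
\[
m(x,y)+m(x,z_\alpha)\le2KD\,s_\alpha(x,y)/r\le M s_\alpha(x,y)/r .
\]
By Lemma~\ref{lem:count}(c) and~\eqref{lp:cost},
\[
\Pr[x,y\text{ is lost}]
=O\Big(\sum_{\alpha\text{ far}}m_\alpha(x,y)+\sum_{\alpha\text{ near}}m_\alpha(x,y)\frac{Ms_\alpha(x,y)}{r}\Big)
=O\big(b_i(x,y)/r\big).
\]
None of the hidden constants depends on $M$, $D$ or $n$.
\end{LabeledProof}

\section{Proofs for Section~\ref{sec:tree}}
\label{proofs:tree}
\begin{LabeledProof}{Lemma~\ref{lem:build}}
The recursive calls are valid, since $C_P\subseteq B(o_P,r_{i-1})$. A portal added at level $l$ is within $r_l/M$ of a point that is already present. So all locations in the tree returned at level $i$ are within $2r_i/M\le r_i$ of $C$. All diameter distances in that tree are therefore at most $4r_i$.

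We prove by induction on $i$ that, in every call at level $i$, every demand $x,y$ satisfies
\begin{equation}
\label{eq:ind}
\E\,q_T(x,y)\le8c\sum_{l=1}^{i}b_l(x,y).
\end{equation}
This is trivial for $i=0$. By~\eqref{lp:sum}, the right side is always at most $8c\lambda\,d(x,y)$. For $i\ge1$, we condition on the portal decomposition and consider the three outcomes.

If the demand is kept, then its path lies in one tree $T_P$. By induction, this outcome contributes at most $8c\sum_{l<i}b_l(x,y)$.

If the demand is lost, then $q_T(x,y)\le4r_i$. By Lemma~\ref{lem:portal}, this outcome contributes at most $4c\,b_i(x,y)$.

If the demand is bridged by $\alpha$, then its path goes from $x$ to $z_\alpha$ in one tree, crosses an edge of length zero, and goes from $z_\alpha$ to $y$ in another tree. Its diameter is at most the sum of the diameters of the two parts. Both parts correspond to demands at level $i-1$, so the conditional expectation is at most $8c\lambda\,s_\alpha(x,y)$. By Lemma~\ref{lem:portal}, \eqref{lp:cost} and~\eqref{eq:M}, these outcomes contribute at most
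\[
\sum_{\alpha\text{ near}}c\,m_\alpha(x,y)\cdot8c\lambda\,s_\alpha(x,y)\le\frac{8c^2\lambda}{M}\,b_i(x,y)\le c\,b_i(x,y).
\]
Adding the three contributions proves~\eqref{eq:ind}.

For the running time, follow a demand $x,y$ from the moment it is created. If $x=y$, it is always kept. Otherwise, since $s_\alpha(x,y)\ge d(x,y)$, it can be bridged only at levels with $r_i\ge M\,d(x,y)$. At such a level, it is bridged with conditional probability at most $cKD\,d(x,y)/r_i$, by Lemma~\ref{lem:portal} and~\eqref{lp:lip}. So the probability that it is ever bridged is at most $2cKD/M\le1/4$.

A bridged demand is replaced by two new ones. The expected number of demands therefore drops by at least half from one generation to the next, and the expected total is $O(n^2)$. Each bridging adds at most two points to the sets $C_P$. Hence the expected number of calls at each of the $L+1$ levels is $O(n^2)$. Each call takes expected time polynomial in the input length, per demand and per point, apart from its recursive calls.
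\end{LabeledProof}

\begin{LabeledProof}{Theorem~\ref{thm:main}}
Solve the linear program with $M=AD^2$. If it is infeasible, then by Lemma~\ref{lem:feasible} no tree embedding meets the targets.

Otherwise, the sampler runs $\Build$, and restarts it whenever it exceeds twice the polynomial bound on its expected time. This conditions on an event of probability at least $1/2$. We obtain a located tree $T$ of polynomial size with
\[
\E\,q_T(x,y)\le16cK\log M\cdot\beta(x,y),
\]
by Lemma~\ref{lem:build} and~\eqref{lp:sum}. We straighten $T$ by Lemma~\ref{lem:straight}, contract the edges of length zero, and remove the extra vertices by Gupta's theorem. These steps lose a constant factor, and $\log M=O(\log2D)$.
\end{LabeledProof}

\begin{LabeledProof}{Corollary~\ref{cor:main}}
Apply Theorem~\ref{thm:main} with $\beta=D\cdot d$ for $D=1,2,4,\dots$, and stop when it first returns a sampler. It does so whenever $D>\Opt$, so we stop with $D\le2\,\Opt$. The sampler has distortion $O(D\log2D)$. In particular $D/2\le\Opt=O(D\log2D)$, and $D$ was computed deterministically.
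\end{LabeledProof}

\section{Conclusions}
We have shown that the best probabilistic tree embedding of a given metric can be matched, in polynomial time, up to a factor logarithmic in its own distortion. Two ideas make the bound independent of the size of the input. Measuring paths by their diameter prevents detours from compounding. Building cell boundaries from sampled cuts lets a pair that is separated at a large scale be rejoined at a small one.

We do not prove a matching lower bound, so the exact dependence of the approximation ratio on $\Opt$ remains to be determined. Our loss arises because a point and a nearby portal may themselves be stretched by a factor of about $D$. A rounding that protects these pairs would improve the ratio. Our linear program is also large, and it would be useful to obtain the same guarantee with a fast combinatorial algorithm.

\begin{thebibliography}{99}
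\bibitem{akpw} N.~Alon, R.~M. Karp, D.~Peleg, and D.~West. A graph-theoretic game and its application to the $k$-server problem. {\em SIAM J. Comput.}, 24:78--100, 1995.
\bibitem{bis} M.~B\u{a}doiu, P.~Indyk, and A.~Sidiropoulos. Approximation algorithms for embedding general metrics into trees. In {\em SODA}, pages 512--521, 2007.
\bibitem{bartal} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In {\em FOCS}, pages 184--193, 1996.
\bibitem{bm} M.~Bonk and D.~Meyer. Quasiconformal and geodesic trees. arXiv:1902.07691.
\bibitem{cfst} S.~Chawla, A.~Filtser, K.~Sheridan, and Y.~Trachtenberg. Bi-Lipschitz extensions and outlier embeddings into trees. arXiv:2601.15470.
\bibitem{ctx} Y.~Chen, Z.~Tan, and H.~Xu. Euclidean tree covers: Sparse cover and Assouad--Nagata dimension. arXiv:2612.50895.
\bibitem{frt} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. {\em J. Comput. Syst. Sci.}, 69:485--497, 2004.
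\bibitem{fg} D.~M. Freeman and C.~Gartland. Lipschitz functions on quasiconformal trees. arXiv:2204.05464.
\bibitem{gartland} C.~Gartland. Hyperbolic metric spaces and stochastic embeddings. arXiv:2406.10986.
\bibitem{gupta} A.~Gupta. Steiner points in tree metrics don't (really) help. In {\em SODA}, pages 220--227, 2001.
\bibitem{kry} S.~Khuller, B.~Raghavachari, and N.~Young. Balancing minimum spanning trees and shortest-path trees. {\em Algorithmica}, 14:305--321, 1995.
\bibitem{kt} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: Metric labeling and Markov random fields. {\em J. ACM}, 49:616--639, 2002.
\bibitem{kr} R.~Krauthgamer and T.~Roughgarden. Metric clustering via consistent labeling. {\em Theory of Computing}, 7:49--74, 2011.
\bibitem{lp} G.~Last and M.~Penrose. {\em Lectures on the Poisson Process}. Cambridge University Press, 2017.
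\bibitem{mst} K.~Munagala, G.~S. Sankar, and E.~Taylor. Probabilistic metric embedding via metric labeling. In {\em APPROX/RANDOM}, 2023.
\end{thebibliography}

\end{document}
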